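\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\ns}{\mathrm{ns}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Bx}{Box}

\begin{document}
\title{Supersingular reduction in $p$-adic Lie towers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
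\maketitle

\begin{abstract}
We study the stable reductions in a $p$-adic Lie tower of \'etale
coverings of a $p$-adic curve, and show that they are governed by the
geometric Sen operator. For a proper curve, we prove that the
supersingular components carry asymptotically all of the genus,
provided that the Sen operator has no multiple zero and its critical
points are classical. Near a classical point of an arbitrary tower,
we prove that the components have bounded genus and repeat
periodically, and we determine where they accumulate.
The main tool is an analyticity theorem for the monodromy of
$p$-adic local systems.
\end{abstract}

\section*{Introduction}
Let $\C$ be a complete algebraically closed extension of $\Qp$, and let
$X$ be a smooth curve over $\C$. A $\Zp$-local system on $X$ defines a
tower of finite \'etale coverings $X_n$, where $X_n$ trivializes it
modulo $p^n$. The Galois group of the tower is a $p$-adic Lie group,
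with Lie algebra $\fg$.

With the Lubin--Tate tower in mind, Imai--Tsushima expressed the
$\ell$-adic cohomology of a wide open curve, functorially, through the
components and the graph of a semi-stable reduction (cf.\ \cite{IT1}).
The problem is then to find the components. Coleman--McCallum did this
for Fermat curves (cf.\ \cite{CMc}). Lepage showed that a
$\Zp(1)$-torsor has Artin--Schreier components near the zeros of its
Hodge--Tate differential (cf.\ \cite{Le}). After computations in low
level (cf.\ \cite{CM}, \cite{IT2}), Weinstein treated the whole
Lubin--Tate tower for $GL_2$ in odd residue characteristic
(cf.\ \cite{We}). There the components are supersingular, have bounded
genus and accumulate at the CM points. These results rest on explicit
equations.

Here we treat general towers, for every $p$. The geometric Sen operator
$\theta$ attaches to each $\lambda\in\fg^*$ a differential
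$\omega_\lambda$ at infinite level. We call a point of $X$ critical if
some nonzero $\omega_\lambda$ has a zero above it. In the Lubin--Tate
tower these are the CM points.

Our main result is Theorem \ref{main}. Suppose that $X$ is proper of
genus at least two, that $\theta$ has no multiple zero, and that the
critical points are classical points. Then the proportion of the genus
of $X_n$ carried by supersingular components of its stable reduction
tends to $1$. So the Newton polygons of the reductions tend to the line
of slope $1/2$. This applies to the maximal abelian coverings of
exponent $p^n$ of every such curve (Corollary \ref{abelian}), and to a
nonempty open set of towers with any given $\fg$ whose dimension is
between $2$ and the genus of $X$ (Proposition \ref{open}). Under a
non-degeneracy condition, the whole new part of the Jacobian has good
supersingular reduction from some level on.

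We also show that the qualitative picture found by Weinstein holds near
every classical point of every tower (Proposition \ref{full} and
Theorem \ref{structure}). Over a small disc, the components have
bounded genus, accumulate exactly at the critical points of the
restricted tower, and repeat periodically as one approaches a point.

We do not give equations for all components, and we do not describe the
tower near a non-classical critical point. Some hypothesis on such
points is needed: the Igusa curves in the modular tower lie over one of
them and carry a positive proportion of the genus.

The proofs start from Theorem \ref{analytic}, which says that the
monodromy along the image of a loop under a map $f$ is a
$\Qp$-analytic function of $f$. We prove it by the Tate--Sen method
(cf.\ \cite{BC}). A linear counterpart, for group actions on
cohomology, is in \cite{DR}. It determines the monodromy group of a
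small disc up to bounded index, in the manner of the ball-box theorem
of \cite{NSW}. Where only the linear and quadratic terms matter, the
reduction is supersingular because quadratic Gauss sums appear, as in
\cite{GV}. An argument modelled on Sard's theorem shows that the rest
is negligible. For local Shimura varieties, a relation between special
points and the failure of smoothness at infinite level was found by
Ivanov--Weinstein and Howe (cf.\ \cite{IW}, \cite{Ho}).

\subsection*{Notation}
We normalize $|p|=p^{-1}$ and fix a generator $\epsilon$ of $\Zp(1)$.
Curves are smooth Berkovich curves without boundary, and a classical
point is a $\C$-valued point. Closed discs have radius in
$|\C^\times|$. We write $D$ for the closed unit disc with coordinate
$u$, and $B(x,j)$ for the closed disc with centre $x$ and radius
$p^{-j}$ in a given coordinate.

A point $y$ of type $2$ has a residue curve, whose genus we call the
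genus of $y$. For a finite map $W\to X$ and $U\subset X$, let $g(W|U)$
be the sum of the genera of the points of $W$ over $U$. Let
$g^{\ns}(W|U)$ be the part of this sum coming from residue curves
whose Jacobian is not supersingular. If $W$ is proper and connected,
its genus is $g(W|X)+h^1(W)$, where $h^1(W)$ is the first Betti number
of its skeleton. We put $M=M_r(\Zp)$, and $V_0=V\cap M$ for a subspace
$V\subset M_r(\Qp)$.

\section{Covering of disc}
This section collects facts on $p$-groups acting on curves
(cf.\ \cite{Ra}, \cite{Lu}). If a group $J$ of automorphisms of $W$
lies in the inertia group of a point $y$ of type $2$, then $J$ fixes
$y$, and the residue curve of $y$ is purely inseparable over that of
its image in $W/J$. The two curves have the same genus, and are both
supersingular or both not. We use this without further mention.

\begin{lem}\label{disc}
Let $W\to B$ be a connected Galois \'etale covering of a closed disc
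whose group is a $p$-group.
\begin{enumerate}
\item There is only one point over the Gauss point. If $I$ is its
inertia group, the reduction of $W/I$ is \'etale over $\mathbb A^1$.
The group $I$ contains the stabilizer of each connected component over
a smaller closed disc.
\item Assume that the covering extends to a larger disc. Then $W$
contains no loop. If $g(W|B)=0$, then $W$ is a closed disc.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a finite \'etale covering of $B$ that is unramified over the
Gauss point. Its ring of power-bounded functions is finite free over
that of $B$ (cf.\ \cite[6.4]{BGR}). The discriminant is a unit on $B$
of absolute value $1$ at the Gauss point, hence everywhere. So the
reduction is \'etale. In particular the covering splits over smaller
discs, and it is trivial if it splits over the Gauss point. A proper
decomposition group would lie in a normal subgroup of index $p$, so
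1 follows.

By 1 for slightly larger discs, a point of type $2$ or $3$ has just
one branch over the direction of increasing radius. A loop would have
two such branches at a point of minimal radius. If $g(W|B)=0$, it
follows that all residue classes of $W$ are open discs, and that the
reduction is a smooth rational curve with one point at infinity.
\end{proof}

\begin{lem}\label{genus}
Let $W\to B(x,j)$ be as in Lemma \ref{disc}.2, with group $Q$. For a
subgroup $J\subset Q$, we have
\[
 \frac{2g\bigl(W/J\,\big|\,B(x,j+1)\bigr)}{[Q:J]}\le
 \min\Bigl\{\ord_p[Q:J],\ 1+\ord_p|J|+\frac{2g(W|B(x,j))}{|Q|}\Bigr\}.
\]
\end{lem}
\begin{proof}
Let $a_J(t)$ be the mean, weighted by local degrees, of the valuation
of the different of $W/J$ over the Gauss point of $B(x,t)$. We use the
following facts from \cite{Lu} and \cite{CTT}. The valuation of the
different is additive in towers, and lies between $0$ and $\ord_p$ of
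the local degree. The function $a_J$ is continuous and piecewise
linear. By the Riemann--Hurwitz formula for wide opens,
$-a_J'(t)=1-\chi_t/[Q:J]$ for all but finitely many $t$, where
$\chi_t$ is the Euler characteristic of the preimage of the open disc
of radius $p^{-t}$.

By Lemma \ref{disc}, $\chi_t$ is the number of components of this
preimage minus twice its total genus. So the left side of the claim is
at most $a_J(j)-a_J(j+1)$, and
$a_1(j)-a_1(j+1)\le 1+2g(W|B(x,j))/|Q|$. Now use
$0\le a_J\le\ord_p[Q:J]$ and $0\le a_1-a_J\le\ord_p|J|$.
\end{proof}

\begin{lem}\label{group}
There is $e_0=e_0(p,r)$ with the following property. If
$H\subset1+p^2M$ is a closed subgroup and $\Lambda$ is the $\Zp$-span
of $\log H$, then $\exp(p^{e_0}\Lambda)\subset H$.
\end{lem}
\begin{proof}
The group $H$ has rank at most $r^2$. So it has a powerful open normal
subgroup $H'$ of index at most $p^{e_0}$, with $e_0$ depending only on
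$p$ and $r$ (\cite[Chapter 3]{DDMS}). Being torsion-free, $H'$ is
uniform, and $\log H'$ is a $\Zp$-module (\cite[Chapter 4]{DDMS}). It
contains $p^{e_0}\log H$.
\end{proof}

\section{Analyticity of monodromy}
Let $S$ be a closed unit polydisc. We regard the space $E$ of functions
on $S$ vanishing at $0$ as a Banach space over $\Qp$. An element
$f\in E$ is a pointed map to a disc, and acts on profinite fundamental
groups.

\begin{thm}\label{analytic}
There are integers $c,m\ge2$, depending only on $p$, with the following
property. Let $\rho\colon\pi_1(B(0,-m),0)\to1+p^cM$ be a continuous
homomorphism, and let $\delta\in\pi_1(S,0)$. For $f\in E$ with
$|f|<1$, we have
\[
 \rho(f_*\delta)=1+\sum_{k\ge1}\Phi_{\delta,k}(f),\qquad
 \log\rho(f_*\delta)=\sum_{k\ge1}F_{\delta,k}(f),
\]
where $\Phi_{\delta,k}$ and $F_{\delta,k}$ are the restrictions to the
diagonal of $\Qp$-multilinear maps $E^k\to M_r(\Qp)$ of norm at
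most $1$.
\end{thm}

We identify the disc with
$\mathbb D=\{|T-1|\le p^{-p/(p-1)}\}\subset\mathbb G_m$ by a homothety
and the exponential, and put $\Pi=\pi_1(\mathbb D,1)$. Adjoining all
$T^{1/p^n}$ gives a connected affinoid perfectoid covering with group
$\Gamma=\gamma^{\Zp}=\Pi/\Pi_0$. Its tilt is
\[
 R=\C^\flat\langle Y^{1/p^\infty}\rangle,\qquad
 Y=(T-1)/(\epsilon-1),\qquad\gamma T=\epsilon T,
\]
where $T$ now stands for $(T^{1/p^n})_n$. Let $\tR$ and $\tR_S$ be the
tilts of the completed universal pro-finite \'etale coverings of
$(\mathbb D,1)$ and $(S,0)$. They have no non-trivial idempotents. We
have $\tR^{\Pi_0}=R$, and $\tR^{\Pi_1}$ is Galois \'etale over $R$ for
each open normal $\Pi_1\subset\Pi_0$ (cf.\ \cite{Sc}, \cite{KL}).

We raise the spectral norms of these rings to the power for which
$|\epsilon-1|$ equals $\eta=p^{-1/p^3}$. For $s\in\{1,1/p\}$, let
$\cW^s(\cdot)$ be the ring of Witt vectors $x=\sum_{n\ge0}p^n[x_n]$
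with $p^{-n}|x_n|^s\to0$. It is a Banach ring for
$|x|_s=\max p^{-n}|x_n|^s$, and the Galois actions on it are continuous
(cf.\ \cite[5.1]{KL}). We have
\begin{equation}\label{witt}
 |[a+b]-[a]-[b]|_s\le p^{-1}\max(|a|,|b|)^s,\quad
 |\varphi x|_{1/p}=|x|_1,\quad |x|_{1/p}\le|x|_1^{1/p}.
\end{equation}
Put $z=([T]-1)/[\epsilon-1]$ and $I=\mathbb Z[1/p]\cap[0,1)$.

\begin{lem}\label{basis}
Each $x\in\cW^s(R)$ is uniquely a sum
$\sum_{i\in I,\,j\ge0}a_{ij}[T]^iz^j$ with $a_{ij}\in\cW^s(\C^\flat)$
tending to $0$. The norm $\|x\|=\max|a_{ij}|_s$ satisfies
$|x|_s\le\|x\|\le p|x|_s$. The terms with $i=0$ and with $i\ne0$ give
a $\gamma$-stable decomposition $\cW^s(R)=\cN^s\oplus\cN^s_\perp$ of
$\cN^s$-modules. On $\cN^s_\perp$ the operator $\gamma-1$ has an
inverse of norm at most $p$.
\end{lem}
\begin{proof}
The $Y^{i+j}$ form an orthonormal basis of $R$. The $T^i$ for $i\in I$
span the same $\mathbb F_p$-space as the $(T-1)^i=(\epsilon-1)^iY^i$.
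So each $x\in R$ is uniquely $\sum x_{ij}T^iY^j$, and
$\eta\max|x_{ij}|\le|x|\le\max|x_{ij}|$. For a null family
$a_{ij}=\sum_np^n[a_{ijn}]$, put
\[
 \sigma(a)=\sum a_{ij}[T]^iz^j,\qquad
 \sigma_0(a)=\sum_np^n\Bigl[\sum_{i,j}a_{ijn}T^iY^j\Bigr].
\]
Then $\sigma_0$ is a bijection onto $\cW^s(R)$ with
$\eta\|a\|\le|\sigma_0(a)|_s\le\|a\|$. By \eqref{witt} we have
$|z-[Y]|_s\le(p\eta)^{-1}$, and so
$|\sigma(a)-\sigma_0(a)|_s\le(p\eta)^{-1}\|a\|$. As
$(p\eta)^{-1}<\eta$, the additive map $\sigma$ satisfies the same
bounds as $\sigma_0$, and it is surjective by successive approximation.

We have $\gamma^nz-z=([\epsilon]^n-1)(z+[\epsilon-1]^{-1})$. Hence
$\gamma$ is an isometry for $\|\cdot\|$, and $\gamma^{p^2}-1$ has norm
at most $\eta^{(p^2-1)s}$ on $\cN^s$. On $[T]^i\cN^s\cong\cN^s$ the
operator $\gamma^{p^2}-1$ acts as
$([\epsilon]^{p^2i}-1)\gamma^{p^2}+(\gamma^{p^2}-1)$. For $i\neq0$ the
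first summand has an inverse of norm at most $\eta^{-ps}\le p$. Since
$p^2-1>p$, so does the sum. Finally $\gamma-1$ divides
$\gamma^{p^2}-1$.
\end{proof}

\begin{lem}\label{descent}
Put $c=4p+3$, and let $\rho\colon\Pi\to1+p^cM$. There is
$v\in GL_r(\cW^1(\tR))$ with $|v-1|_1<1$ such that
\[
 P=\varphi(v)v^{-1}\quad\text{and}\quad
 U_g=g(v)\rho(g)^{-1}v^{-1}\quad(g\in\Pi)
\]
have entries in $\cN^{1/p}$, satisfy $\|P-1\|,\|U_g-1\|\le p^{-3}$, and
$U_g$ depends only on the image of $g$ in $\Gamma$.
\end{lem}
\begin{proof}
Let $\Pi_0$ act on matrices by $h*v=h(v)\rho(h)^{-1}$. Suppose that
$|h*v-v|_1\le b$ for all $h$. Choose an open normal $\Pi_1$ on which
this holds with $p^{-2}b$. Choose $\alpha_0\in\tR^{\Pi_1}$ of trace $1$
over $R$. Taking a $p$-power root, we may assume $|\alpha_0|<p$. By
\eqref{witt}, $\alpha=[\alpha_0]/\mathrm{tr}[\alpha_0]$ is defined and
$|\alpha|_1\le p$. Put $v'=\sum\tau*(\alpha v)$, summed over
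representatives of $\Pi_0/\Pi_1$. Then $|v'-v|_1\le pb$ and
$|h*v'-v'|_1\le p^{-1}b$. Starting from $v=1$, we obtain in the limit
an invariant $v$ with $|v-1|_1\le p^{1-c}$. Now $P$ and $U_g$ have
entries in $\cW^{1/p}(R)$ and $\cW^1(R)$, and $U_g$ depends only on the
image of $g$.

Write $U=U_\gamma=U_0+U_\perp$ as in Lemma \ref{basis} with $s=1$. We
have $\|U-1\|\le b=p^{2-c}$. Replace $v$ by $(1+N)v$, where
$N=-(\gamma-1)^{-1}U_\perp$. This replaces $U$ by $U_0$ plus a matrix
of norm at most $p^3b\|U_\perp\|\le p^{-1}\|U_\perp\|$. Iterating, we
arrange that $U$ has entries in $\cN^1$ and $|v-1|_1\le p^{3-c}$. The
relation $U_{gg'}=g(U_{g'})U_g$ and continuity show that all $U_g$
have entries in $\cN^1$.

By \eqref{witt}, the matrices $P$, $U_g$ and $\varphi(U)$ are within
$p^{-4}$ of $1$ for $|\cdot|_{1/p}$. Both $\cN^1$ and $\varphi(\cN^1)$
lie in $\cN^{1/p}$. So the identity $\gamma(P)=\varphi(U)PU^{-1}$ also
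holds for $P_\perp$. It gives
$\|(\gamma-1)P_\perp\|\le p^{-3}\|P_\perp\|$, whence $P_\perp=0$.
\end{proof}

Let $\cB$ be the completion of $\cW^1(\tR_S)[1/p]$ for
$\max(|\cdot|_1,|\cdot|_{1/p})$, and let $\cB'$ be that of
$\cW^{1/p}(\tR_S)[1/p]$ for $|\cdot|_{1/p}$. By the Hahn--Banach
theorem, there is a $\Qp$-linear form $\mu$ on $\cB$ of norm $1$ with
$\mu(1)=1$ that factors through evaluation at the base point.

\begin{lem}\label{inverse}
The map $(\varphi-1,\mu)\colon\cB\to\cB'\oplus\Qp$ has a $\Qp$-linear
left inverse $\Psi$ of norm at most $p^2$.
\end{lem}
\begin{proof}
Let $x\in\cW^1(\tR_S)[1/p]$, and suppose that
$(\varphi-1)x=\sum_np^n[w_n]$ has norm at most $1$. The series
$y=\sum_{n<0}\sum_{l\ge0}p^n[w_n^{p^l}]$ converges and has norm at most
$1$ in $\cB$, and $(\varphi-1)(x+y)=\sum_{n\ge0}p^n[w_n]$. Since
$\tR_S^{\varphi=1}=\mathbb F_p$, we can remove the negative powers of
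$p$ one by one, and write $x+y=a+x'$ with $a\in\Qp$ and
$x'\in\cW^1(\tR_S)$. If $|x'|_1>1$, then \eqref{witt} gives
$|(\varphi-1)x'|_{1/p}=|x'|_1>1$, which is false. So $x$ is within
distance $1$ of $\Qp$.

By scaling and density, $|x|\le p\max(|(\varphi-1)x|,|\mu(x)|)$ on
$\cB$. Rounding the norm of $\cB$ up to a power of $p$ makes $\cB$
spherically complete. So the inverse extends from the image, with the
loss of one more factor $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
Call a map from a ball around $0$ in $E$ to a Banach space analytic if
it is a sum of homogeneous polynomials whose $k$-linear maps have norm
at most $C^{k+1}$. Here $C$ and the radius of the ball are to depend
only on $p$.

For $|f|\le p^{-p/(p-1)}$, the pointed map
$\exp f\colon S\to\mathbb D$ lifts to the universal coverings, and
gives $f^*\colon\tR\to\tR_S$. The element $T_f=f^*T$ is the system of
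roots of $\exp f$ that equal $1$ at the base point. Hence
$T_{f+f'}=T_fT_{f'}$, and $|[T_f]-1|_{1/p}\le\eta^{1/p}$. So
$f\mapsto\log[T_f]\in\cB'$ is additive and bounded, and therefore
$\Zp$-linear. It follows that $[T_f]$ and $f^*z$ are analytic near
$f=0$, and hence so is $f^*P$. On a smaller ball, all homogeneous terms
of $f^*P-1$ are bounded by $p^{-3}$.

Put $v_f=f^*v$. Then $(\varphi-1)v_f=(f^*P-1)v_f$, and $\mu(v_f)$ does
not depend on $f$. Therefore
\[
 v_f=\Psi\bigl((f^*P-1)v_f,\ \mu(v_0)\bigr).
\]
As $p^2p^{-3}<1$, this equation is solved by a geometric series. So
$v_f$ is analytic.

The image of $f_*\delta$ in $\Gamma$ is $\gamma^{\kappa(f)}$, where
$\delta(T_f)=\epsilon^{\kappa(f)}T_f$. Thus $\kappa$ is linear. Let $L$
be the operator $x\mapsto\gamma(x)U_\gamma$ on $M_r(\cN^{1/p})$. We
have $U_{\gamma^n}=L^n(1)$ and $\|L^{p^2}-1\|\le\eta^{1/p}$. After
inverting $p$ and completing, we get
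$U_{\gamma^\kappa}=\exp(p^{-2}\kappa\log L^{p^2})(1)$ for small
$\kappa$. So $f^*U_{f_*\delta}$ is analytic. Hence
\[
 \rho(f_*\delta)=v_f^{-1}\,(f^*U_{f_*\delta})^{-1}\,\delta(v_f)
\]
is analytic with values in $M_r(\cB')$. Applying a linear form on
$\cB'$ of norm $1$ that fixes $1$, we get coefficients in $M_r(\Qp)$.
The value at $0$ is $1$. Rescaling $f$ by a constant gives the bounds
for $\Phi_{\delta,k}$ and for $F_{\delta,k}$.
\end{proof}

\section{Monodromy and Sen operator}
A \emph{tower} over a curve $X$ is a pro-\'etale $G$-torsor
$X_\infty\to X$, where $G\subset GL_r(\Zp)$ is closed with Lie algebra
$\fg$. We put $G_n=G\cap(1+p^nM)$, $X_n=X_\infty/G_n$ and
$d_n=[G:G_n]$. The geometric Sen operator $\theta$ is a $G$-equivariant
section of $\fg\otimes\widehat{\mathcal O}\otimes\Omega^1_X$ on
$X_\infty$, compatible with pullback (cf.\ \cite{Fa}, \cite{RC}). We
put $\omega_\lambda=\lambda(\theta)$ for $\lambda\in\fg^*$.

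\begin{defn}
For $\tx\in X_\infty$, let $V(\tx)\subset\fg$ be the smallest
$\Qp$-subspace whose scalar extension contains $\theta(\tx)$. Let
$\fh$ be the sum of all $V(\tx)$, which is a $G$-stable ideal.
\begin{enumerate}
\item A point $x\in X$ is critical if $V(\tx)\ne\fh$ for $\tx$ over
$x$. We write $Z$ for the set of critical points.
\item The tower is full if $\fh=\fg$ and $Z$ consists of classical
points.
\item $\omega_\lambda$ has a multiple zero at a classical point $\tx$
if $|\omega_\lambda/du|=O(p^{-2j})$ on the connected component over
$B(x,j)$ containing $\tx$. We say that $\theta$ has a multiple zero at
$x$ if all $\omega_\lambda$ have one at $\tx$.
\end{enumerate}
\end{defn}

The set $Z$ is closed, since $|\omega_\lambda/du|$ is continuous in
$(\lambda,\tx)$ and the unit sphere of $\fh^*$ is compact.

We call a disc $B(x,2)\subset X$ \emph{standard} if its coordinate
extends to a disc $B(x,-m)\subset X$ over which $X_c$ splits. Let
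$U\subset X$ be an affinoid with an \'etale coordinate $u$. The
operator $d/du$ is bounded on the algebras of $U$ and of its preimage
in $X_c$, so Taylor series converge on a fixed radius. Hence, after
rescaling $u$, every classical point of $U$ is the centre of a standard
disc in $U$.

Let $\tx$ lie over a classical point $x$ of a standard disc, and let
$\rho_{\tx}$ be the monodromy representation at $\tx$.
Theorem \ref{analytic} gives
\[
 \psi_{\tx,\delta}(f):=\log\rho_{\tx}\bigl((x+f)_*\delta\bigr)
 =\sum_{k\ge1}F_{\tx,\delta,k}(f).
\]
Let $A_k(\tx)\subset M$ be the $\Zp$-span of the $F_{\tx,\delta,k}(u)$
for $\delta\in\pi_1(D,0)$. It contains
$F_{\tx,\delta,k}(f)=F_{\tx,f_*\delta,k}(u)$ for all $S$, $\delta$ and
$|f|\le1$. Let $V_k(\tx)$ be the $\Qp$-span of
$A_1(\tx),\dots,A_k(\tx)$. For $j\ge2$, let $\tB(\tx,j)$ be the
connected component over $B(x,j)$ containing $\tx$, and let $H(\tx,j)$
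be its stabilizer. For an integer $j$, the set $\log H(\tx,j)$ consists
of the $\psi_{\tx,\delta}(p^ju)$. Let $\Lambda(\tx,j)$ be its
$\Zp$-span.

We fix a component $\tB$ over a standard disc, and write $\fm$ for the
Lie algebra of its stabilizer. Then $A_k(\tx)\subset\fm_0$ for
$\tx\in\tB$.

\begin{thm}\label{box}
There are integers $s\ge2$ and $e$ with the following property. For all
classical $\tx\in\tB$ and all integers $j\ge2$, the module
$\Bx(\tx,j)=\sum_{k\le s}p^{jk}A_k(\tx)$ contains $p^{js}\fm_0$, and
\[
 \exp\bigl(p^e\Bx(\tx,j)\bigr)\subset H(\tx,j)\subset\exp\Bx(\tx,j).
\]
In particular $H(\tx,j)$ has Lie algebra $\fm$, and
$[H(\tx,j):H(\tx,j+2)]$ is bounded independently of $\tx$ and $j$.
\end{thm}
\begin{proof}
The lattice $\Lambda(\tx,2)\subset\fm$ does not depend on $\tx$. Choose
$s\ge2$ such that it contains $p^{2s}\fm_0$. We have
$\Lambda(\tx,j)\subset\Bx(\tx,j)+p^{j(s+1)}\fm_0$ for all $j$.
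Nakayama's lemma gives $p^{2s}\fm_0\subset\Bx(\tx,2)$. Multiplying by
$p^{(j-2)s}$, we get $p^{js}\fm_0\subset\Bx(\tx,j)$. So
$\Lambda(\tx,j)\subset\Bx(\tx,j)$.

Interpolate the values $\psi_{\tx,\delta}(tp^ju)$ at $t=1,\dots,s$.
With $e_1$ the valuation of the Vandermonde determinant, we obtain
\[
 p^{e_1}\Bx(\tx,j)\subset\Lambda(\tx,j)+p^{j(s+1)}\fm_0
 \subset\Lambda(\tx,j)+p^j\Bx(\tx,j).
\]
For $j>e_1$, Nakayama's lemma and Lemma \ref{group} give the first
inclusion. The smaller $j$ are covered by increasing $e$. The last
claim follows from $p^{2s}\Bx(\tx,j)\subset\Bx(\tx,j+2)$ by counting
modulo $p^n$.
\end{proof}

\begin{lem}\label{sen}
For every linear form $\lambda$, the numbers $\sup|\lambda(A_1(\tx))|$
and $|(\omega_\lambda/du)(\tx)|$ agree up to a factor bounded in terms
of $p$. In particular $V_1(\tx)=V(\tx)$.
\end{lem}
\begin{proof}
Let $\widetilde D$ be the universal covering of $D$. The Hodge--Tate
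map
$\HT\colon H^1(\pi_1(D),\widehat{\mathcal O}(\widetilde D))\to\Omega^1(D)$
is bounded on cocycles, and sends the Kummer character of a unit $h$ to
$dh/h$. For $a\in\C$, let $\chi_a$ be $p^{-N}$ times the Kummer
character of $\exp(p^Nau)$, with $N$ large. Then $\HT(\chi_a)=a\,du$.
Also $\sup|\chi_a|$ is comparable to $|a|$, because $\exp(bu)$ is a
$p^n$-th power exactly when $|b/p^n|<p^{-1/(p-1)}$.

We recall the construction of $\theta$ in the toric chart
$\exp(u-u(x))$, with Kummer character $\kappa$. Over a small disc
around $x$, there are a matrix $\Theta$ of analytic functions and an
invertible matrix $\Xi$ on the completed universal covering such that
$\delta(\Xi)=\exp(\kappa(\delta)\Theta)\,\Xi\,\rho_{\tx}(\delta)$. If
$\Xi=1$ at the base point, then $\theta(\tx)=\pm\Theta(x)du$.

The pullbacks $\Xi_j$ by $x+p^ju$ tend uniformly to $1$, since $\Xi$ is
a uniform limit of functions of finite level. So the coboundaries
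$p^{-j}(\delta-1)\Xi_j$ tend uniformly to
$\chi_1(\delta)\Theta(x)+F_{\tx,\delta,1}(u)$. Therefore the character
$\chi(\delta)=\lambda(F_{\tx,\delta,1}(u))$ satisfies
$\HT(\chi)=a\,du$, where $a=\pm(\omega_\lambda/du)(\tx)$.

It remains to see that $\chi'=\chi-\chi_a$ vanishes. Represent an
integral multiple of $\chi'$ modulo $p^n$ by a unit $h_n$ with
$h_n(0)=1$. Then $dh_n/h_n\to0$, so $h_n\to1$ on $B(0,2)$. Hence the
pullback of $\chi'$ by $p^2u$ is zero. By linearity this pullback is
$p^2\chi'$.
\end{proof}

\begin{lem}\label{second}
We have $[V_1(\tx),V_1(\tx)]\subset V_2(\tx)$. If $\lambda$ vanishes on
$V_2(\tx)$, then $\omega_\lambda$ has a multiple zero at $\tx$.
\end{lem}
\begin{proof}
The term $F_2$ of a commutator of two loops is the bracket of their
terms $F_1$. If $\lambda(V_2(\tx))=0$, then $\lambda$ is $O(p^{-3j})$
on $\Lambda(\tx,j)$. By Theorem \ref{box}, this module contains
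$p^{e+j}A_1(\tx')$ for every classical $\tx'\in\tB(\tx,j)$. Now apply
Lemma \ref{sen}.
\end{proof}

We call a critical point of a full tower \emph{non-degenerate} if
$V_2(\tx)=\fg$. By Lemma \ref{second}, this holds if
$V(\tx)+[V(\tx),V(\tx)]=\fg$. It also holds if no $\omega_\lambda$ with
$\lambda\ne0$ has a multiple zero at $\tx$.

\section{Component over small disc}
We keep $\tB$, $\fm$, $s$ and $e$ as above. In this section $\tx$ is a
classical point of $\tB$, and $j\ge2$ is an integer.

\begin{prop}\label{quadratic}
We have $g(X_n|B(x,j))=0$ for $n\le2j$, and $g^{\ns}(X_n|B(x,j))=0$ for
$n\le3j$.
\end{prop}
\begin{proof}
Both properties pass to quotient curves, so we take $n=2j$ and $n=3j$.
A point of type $2$ is the Gauss point of a closed disc
$B'\subset B(x,j)$. Choose a centre and regard $B'$ as an additive
group. Let $W_2\to W_1\to B'$ be pointed components of $X_{3j}$ and
$X_{2j}$.

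For a pointed map $f$ to $B'$, we have
$\rho(f_*\delta)\equiv1+\Phi_{\delta,1}(f)$ modulo $p^{2j}$, and
$\Phi_{\delta,1}$ is additive. So the addition of $B'$ lifts to a
pointed map $W_1\times W_1\to W_1$, and likewise the inverse. By
uniqueness of lifts, $W_1$ is a commutative group. Its reduction is a
reduced connected group that is finite over $\mathbb G_a$, hence is
$\mathbb G_a$. So $W_1$ is a closed disc. This proves the first claim.

The covering $W_2\to W_1$ is abelian, and is classified by the
homomorphism $\xi=\rho-1\colon\pi_1(W_1)\to p^{2j}M/p^{3j}M$. Modulo
$p^{3j}$, the function $\rho(f_*\delta)$ is a polynomial of degree at
most $2$ in $f$, so its third difference vanishes. Thus
\begin{equation}\label{cube}
 \sum_{I\subset\{1,2,3\}}(-1)^{|I|}m_I^*\xi=0\quad\text{on }W_1^3,
\end{equation}
where $m_I$ is the sum of the coordinates in $I$. By Lemma \ref{disc},
the quotient of $W_2$ by inertia reduces to a connected abelian \'etale
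covering $Y\to\mathbb G_a$. Its class satisfies \eqref{cube}, because a
connected \'etale covering of the reduction of $W_1^3$ lifts to a
connected covering. We must show that $Y$ is supersingular.

Spreading out and specializing, we may assume that $Y$ is defined over
$\mathbb F_q$ and splits over $0$. For a character of its group, let
$t\colon\mathbb F_{q^l}\to\mu_{p^\infty}$ be the trace function. By
\eqref{cube}, $b(x,y)=t(x+y)/t(x)t(y)$ is a bicharacter. So
$\tau=\sum_xt(x)$ satisfies
\[
 \tau\bar\tau=\sum_yt(y)\sum_xb(x,y)\equiv0\pmod{q^l}.
\]
There is only one prime over $p$ in $\mathbb Q(\mu_{p^\infty})$, so
$q^{l/2}$ divides $\tau$. Summing over the characters, $q^{l/2}$
divides $|Y(\mathbb F_{q^l})|$ for all $l$. As a connected $p$-group
covering of $\mathbb A^1$, the curve $Y$ has one point at infinity. So
$q^{l/2}$ divides the $l$-th power sum of its Frobenius eigenvalues
for all $l$. Hence all slopes are at least $1/2$, and by symmetry they
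equal $1/2$.
\end{proof}

If $V=V_1(\tx)\ne\fm$, we put $d=\dim V$, and let $k\ge2$ be the least
integer with $V_k(\tx)\ne V$. It exists by Theorem \ref{box}. If
$k\ge3$, then $V$ is a Lie subalgebra by Lemma \ref{second}.

\begin{prop}\label{lower}
Assume $V\ne\fm$. For every large $b$ and all $j\ge b$, we have, with
$n=kj+b$,
\[
 g(X_n|B(x,j))\ge d_n\,p^{-(k-1)dj-br^2}.
\]
\end{prop}
\begin{proof}
Let $W$ be the component of $X_n$ over $B(x,j)$ under $\tx$, and let
$Q$ be its group. Since $\Lambda(\tx,j)\subset p^jV_0+p^{kj}M$, we have
$|Q|\le p^{(k-1)dj+br^2}$. So it suffices to show that $W$ has a point
of positive genus.

Choose a linear form $\lambda\colon M\to\Zp$ vanishing on $V_0$, and
$\delta$ such that $\alpha=\lambda(F_{\tx,\delta,k}(u))\ne0$. Choose
$i\ge2$ with $i+\ord_p(k\alpha)<ik$, and let $b>ik$. Suppose that $W$
has no point of positive genus. By Lemma \ref{disc} it is a disc, with
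a coordinate $w$.

For $1\ne h\in Q$, the function $hw-w$ has no zero, so it has constant
absolute value $r_h$. The distance between the images in $B(x,j)$ of
two points $w,w'$ is a constant times $\prod_h|w'-hw|$. If $w'$ is
closest to $w$ in the orbit of $w$, the product is
$|w'-w|\prod_{h\ne1}\max(|w'-w|,r_h)$. Hence the components over all
discs of radius $p^{-j-i}$ are discs of one radius $r'$, and have the
same stabilizer. This stabilizer is the image of $H(\tx,j+i)$.

Lift the maps $x+p^ju$ and $x+(1+p^i)p^ju$ to pointed maps from a
connected covering of $D$ to $W$. At each point, the second lift is
within $r'$ of a translate of the first. By connectedness it is within
$r'$ of the first lift itself. Put $a=\psi_{\tx,\delta}(p^ju)$ and
$a'=\psi_{\tx,\delta}((1+p^i)p^ju)$. We conclude that
\[
 y:=\log(e^{-a}e^{a'})\in\Lambda(\tx,j+i)+p^nM,
\]
and so $\ord_p\lambda(y)\ge kj+ik$.

On the other hand, $a$ and $a'$ are congruent modulo $p^{kj}M$ to
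elements of one Lie subalgebra contained in $V$. This is $V$ if
$k\ge3$, and the span of $F_{\tx,\delta,1}(u)$ if $k=2$. The non-linear
part of the Campbell--Hausdorff series has Lipschitz constant at most
$p^{1-j}$ on $p^jM$. Therefore
\[
 \lambda(y)\equiv\lambda(a'-a)\equiv\bigl((1+p^i)^k-1\bigr)p^{kj}\alpha
 \pmod{p^{kj+j-1}}.
\]
So $\ord_p\lambda(y)=kj+i+\ord_p(k\alpha)<kj+ik$, a contradiction.
\end{proof}

\begin{prop}\label{full}
The tower $\tB$ over a standard disc is full: $V(\ty)=\fm$ for every
$\ty\in\tB$ over a non-classical point. In any tower, $V(\ty)$ is a Lie
subalgebra for every $\ty$ over a non-classical point.
\end{prop}
\begin{proof}
Let $u$ be an \'etale coordinate near the image of $\ty$. Over a
complete algebraically closed extension $\C'$, the point $\ty$ lifts to
a classical point $\tx'$, and $u(x')$ has positive distance from $\C$.
Semi-stable reduction commutes with this base change. So a point of
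positive genus of any $X_{n,\C'}$ is sent by $u$ to the Gauss point of
a disc with centre in $\C$. Hence no such point lies over a small disc
around $x'$. By Proposition \ref{lower} over $\C'$, the space
$V(\ty)=V(\tx')$ is the Lie algebra of the monodromy of any standard
disc containing $x'$. The monodromy of a disc defined over $\C$ is not
changed by the extension.
\end{proof}

\begin{prop}\label{regular}
Consider any tower, and an affinoid $U\subset X\setminus Z$ with an
\'etale coordinate. There is $N\ge2$ such that the normal subgroup
$H_N=\exp(p^N\fh_0)$ of $G$ maps into the inertia group of each point
of type $2$ of each $X_n$ over $U$ that has positive genus, or whose
image in $X_2$ lies in no open disc.
\end{prop}
\begin{proof}
Choose standard discs around all classical points of $U$ as above.
Their Lie algebras are $\fh$ by Proposition \ref{full}. By Lemma
\ref{sen} and compactness, there is $a$ with
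$A_1(\tx)\supset p^a\fh_0$ for all classical $\tx$ over $U$. For $j>a$,
Nakayama's lemma gives $\Lambda(\tx,j)=p^jA_1(\tx)$. So
$H(\tx,j)\supset\exp(p^{j+a+e_0}\fh_0)$.

Put $j_1=a+e_0+2$. Consider the boundary point of $\tB(\tx,t)$ for
$t\ge j_1$, and put $j=\lfloor t\rfloor$. By Lemma \ref{disc}, its
inertia group contains $H(\tx,j+1)$, and hence $H(\tx,j)\cap G_{2j}$.
By Proposition \ref{quadratic}, its genus is zero at every level. Thus
no point as in the statement lies over a disc $B(x,j_1)$.

Let $y$ be a point as in the statement. Almost every branch at $y$ is
an open disc over $U$ whose stabilizer is the inertia group of $y$.
Take a classical $\tx$ above such a branch. The disc $B(x,j_1)$ misses
the image of $y$, so it lies in the image of the branch. Hence
$H(\tx,j_1)$ stabilizes the branch. We can take $N=j_1+a+e_0$.
\end{proof}

The next lemma replaces the estimate in Sard's theorem. It gains a
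factor $p^j$ over the exponent in Proposition \ref{lower}.

\begin{lem}\label{sard}
Assume $V\ne\fm$ and $V_2(\tx)\ne0$. For every large $b$ and all
$j\ge b$, there is a $\Zp$-module $P\subset M_r(\Qp)$ such that
$|(P+M)/M|\ge p^{(k-1)dj+j-b}$ and
\[
 P\subset p^{-kj}\bigl(A_1(\tx')+A_2(\tx')\bigr)+M
 \quad\text{for all classical }\tx'\in\tB(\tx,j).
\]
\end{lem}
\begin{proof}
If $k=2$, take $P=p^{-3j}\Lambda(\tx,j)$. The inclusion holds because
$\Lambda(\tx,j)=\Lambda(\tx',j)$. The bound holds because $P$ contains
$p^{e-j}(A_1(\tx)+A_2(\tx))$, which has rank at least $d+1$.

Let $k\ge3$, so that $d\ge1$. Put $L=p^jV_0+p^{kj}M$. Choose an \'etale
path $\beta$ in $D$ from $0$ to a classical point $w$, whose image
under $x+p^ju$ transports $\tx$ to $\tx'$. For a classical
$\ty\in\tB$ and $\tau\in\Zp$, let $\ty_\tau$ be the transport of $\ty$
along the image of $\beta$ under $y+\tau p^ju$.

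Fix $\delta\in\pi_1(D,0)$. Let $\delta^\sharp\in\pi_1(D^2,0)$ be the
loop that follows $\beta\times0$, then $w\times\delta$, and returns.
Then
$\psi_{\ty_\tau,\delta}(tu)=\psi_{\ty,\delta^\sharp}(\tau p^ju_1+tu_2)$.
The coefficient of $t$ gives
\[
 F_{\ty_\tau,\delta,1}(u)=\sum_{a\ge0}c_a(\ty)p^{ja}\tau^a,\qquad
 c_a(\ty)\in V_{a+1}(\ty)\cap M,\quad c_1(\ty)\in A_2(\ty).
\]
Call this series $\Theta(\tau)$ for $\ty=\tx$, and $\Theta_1(\tau)$ for
$\ty=\tx'$. We have $c_a(\tx)\in V_0$ for $a\le k-2$. The term $a=k-1$
cancels in the following sum, so
\begin{equation}\label{euler}
 (k-1)\Theta(1)-\Theta'(1)=\sum_a(k-1-a)c_a(\tx)p^{ja}
 \equiv(k-1)\Theta(0)\pmod L.
\end{equation}

We have $\tx_{1+\tau}=\tx'_\tau h(\tau)$ with $h(0)=1$. Here $h(\tau)$
is the monodromy, under $x+p^j(u_1+\tau u_2)$, of the triangle in $D^2$
formed by $\beta\times0$, $w\times\beta$ and the diagonal image of
$\beta$. So $\log h(\tau)$ is a power series with coefficients in $L$.
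Differentiating $\Theta(1+\tau)=h(\tau)^{-1}\Theta_1(\tau)h(\tau)$, we
get
\[
 \Theta'(1)=p^jc_1(\tx')+[\Theta(1),h'(0)].
\]
The bracket lies in $[p^{-j}L,L]$, which is contained in $L$ since $V$
is a subalgebra. Also $\Theta(1)\in A_1(\tx')$. As $\delta$ varies,
\eqref{euler} gives
\[
 (k-1)A_1(\tx)\subset A_1(\tx')+A_2(\tx')+p^jV_0+p^{kj}M.
\]
Choose $b_0$ with $p^{b_0}V_0\subset(k-1)A_1(\tx)$. For $j>b_0$,
Nakayama's lemma shows that $P=p^{b_0-kj}V_0$ satisfies the inclusion.
The bound holds because $kd\ge(k-1)d+1$.
\end{proof}

\section{Stable reduction of tower}
For a classical point $\tx$, consider the residue field extension at
the boundary point of $\tB(\tx,t)$. Its maximal separable subextension
is finite by Lemma \ref{disc} and Theorem \ref{box}. Let $Y(\tx,t)$ be
the corresponding curve. The residue curves at all high levels are
purely inseparable over it.

By Proposition \ref{full}, the next theorem applies to a connected
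component of any tower over a small disc around any classical point.

\begin{thm}\label{structure}
Consider a full tower over a curve $X$. Let $\Sigma\subset X$ be the
set of images of the points of positive genus of all $X_n$.
\begin{enumerate}
\item The set of accumulation points of $\Sigma$ is $Z$. Over a compact
subset of $X\setminus Z$, the map $X_{n+1}\to X_n$ is, for large $n$,
bijective on points of positive genus and purely inseparable on their
residue curves.
\item Over a compact subset of $X$, the genera of the points of all
$X_n$ are bounded.
\item For every classical $\tx$, we have $Y(\tx,t+1)\cong Y(\tx,t)$ for
all large $t$.
\item A non-degenerate critical point has a neighbourhood $U$ with
$g^{\ns}(X_n|U)=0$ for all $n$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{full}, $\fm=\fg$ for each standard disc. The group
$H_N$ of Proposition \ref{regular} is open. So 1 follows from that
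proposition and Proposition \ref{lower}.

For 2, it remains to treat a neighbourhood of a classical point.
Consider the boundary point of $\tB(\tx,t)$ with $j+1\le t<j+2$, where
$j\ge2$ is an integer. Its inertia group contains $H(\tx,j+2)$, whose
index in $H(\tx,j)$ is bounded by Theorem \ref{box}. Apply the first
bound of Lemma \ref{genus}, with $J$ the image of $H(\tx,j+2)$.

For 3, choose a decomposition $\fm=\bigoplus_k\fm^k$ with
$V_k(\tx)=\bigoplus_{i\le k}\fm^i$. Let $\Delta_j$ act on $\fm^k$ by
$p^{jk}$. By Theorem \ref{box}, there is a lattice $L\subset\fm$ with
$\exp(\Delta_jL)\subset H(\tx,j+1)$ for all $j\ge2$. Let $a\in\C$ with
$p^{-1}<|a|\le1$. As $j\to\infty$, the elements
$\Delta_j^{-1}\psi_{\tx,\delta}(p^jau)$ converge uniformly in $\delta$
and $a$. So the set $\Pi'$ of those $\delta$ for which this element
lies in $L$ is independent of $j\ge j_0$, with $j_0$ independent of
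$a$.

Pull the tower back to $D$ by $x+p^jau$. The kernel of its monodromy
lies in $\Pi'$, and $\Pi'$ maps into the inertia group at the Gauss
point. Hence the maximal subcovering unramified at the Gauss point for
one $j\ge j_0$ is a subcovering of the pullback for any other. So these
maximal subcoverings coincide, and so do their reductions.

For 4, Theorem \ref{box} gives $a$ with
$p^{2j+a}\fm_0\subset\Lambda(\tx,j)$ for all $j$. Fix $j\ge a+e+2$, and
let $\tx'\in\tB(\tx,j)$ be classical. Since
$\Lambda(\tx,j)=\Lambda(\tx',j)$, Nakayama's lemma gives
$p^{2j+a}\fm_0\subset p^jA_1(\tx')+p^{2j}A_2(\tx')$. So, for $i\ge j$,
\[
 H(\tx',i+1)\supset\exp(p^{2i+2+a+e}\fm_0)\supset H(\tx',i)\cap G_{3i}.
\]
Thus, for $i\le t<i+1$, the residue curves at the boundary of
$\tB(\tx',t)$ are purely inseparable over the one at level $3i$ from
that level on. Now apply Proposition \ref{quadratic}.
\end{proof}

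\begin{thm}\label{local}
Consider any tower, and a classical point $x_0$ at which $\theta$ has
no multiple zero. Assume that $g(X_n|U)=O(d_n)$ for some neighbourhood
$U$ of $x_0$, as is the case if $X$ is proper. Then
$g^{\ns}(X_n|U')=o(d_n)$ for some neighbourhood $U'$ of $x_0$.
\end{thm}
\begin{proof}
By Lemma \ref{second}, $V_2(\tx_0)\ne0$. So
$\Lambda(\tx_0,j)\not\subset p^{3j}M$ for some $j$, and then
$V_2\ne0$ at all classical points of $\tB(\tx_0,j)$. Rescaling the
coordinate, we may assume that this holds over a standard disc
$B(x_0,2)\subset U$. We replace the tower by a component $\tB$ over
this disc. It is full, and $g(X_n|B(x_0,2))\le Cd_n$ for some $C$.

On the compact space $B(x_0,3)$, consider the measures
$\nu_n=g^{\ns}(X_n|\,\cdot\,)/d_n$. Let $\nu$ be their weak limit along
a non-principal ultrafilter. It suffices to show that $\nu=0$. Note
that $\nu(O)\le\limsup\nu_n(O)$ for open $O$.

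Near a non-critical point, take $H_N$ as in Proposition \ref{regular},
and let $J$ be its image in $G/G_n$. By Lemma \ref{genus}, a
neighbourhood of the point has $\nu_n$-measure at most
$(1+\ord_p|J|+2C)/|J|$. This tends to $0$, because $\fm\ne0$. So $\nu$
is carried by $Z$, which consists of classical points.

Let $Z(k,d,b)$ be the set of critical points in $B(x_0,3)$ with given
$k$ and $d$, for which Proposition \ref{lower} and Lemma \ref{sard}
hold with the constant $b$. There are countably many such sets, so it
suffices to show that each has outer measure zero. Below, the implied
constants do not depend on $j\ge b$ or on $x\in Z(k,d,b)$.

By Proposition \ref{lower}, the number of distinct discs $B(x,j+2)$
with $x\in Z(k,d,b)$ is $O(p^{(k-1)dj})$. Each lies in an open disc
inside $B(x,j+1)$. So it is enough to prove
\begin{equation}\label{goal}
 \limsup_n\nu_n(B(x,j+1))=O\bigl(j\,p^{-(k-1)dj-j}\bigr).
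\end{equation}

Fix $j$, and take $P$ as in Lemma \ref{sard}. For large $n$, the image
$J$ of $\exp(p^nP)$ modulo $p^n$ is a group isomorphic to $(P+M)/M$.
Let $W$ be the image of $\tB(\tx,j)$ in $X_n$. Let $y\in W$ be a point
whose residue curve is not supersingular. It is the image of the
boundary point of some $\tB(\tx',t)\subset\tB(\tx,j)$. Put
$i=\lfloor t\rfloor+1$. By Proposition \ref{quadratic}, $i<n/3+1$. The
inertia group of $y$ contains the image of
\[
 H(\tx',i)\supset\exp\bigl(p^{e+2i}(A_1(\tx')+A_2(\tx'))\bigr).
\]
For large $n$ we have $e+2i\le n-kj$, so this inertia group contains
$J$. Since $J$ does not depend on $y$, we obtain
\[
 g^{\ns}(W|B(x,j+1))\le g(W/J\,|\,B(x,j+1)),
\]
unless the left side is zero. All components over $B(x,j)$ are
conjugate. So Lemma \ref{genus} gives
$\nu_n(B(x,j+1))\le(1+\ord_p|J|+2C)/|J|$. As
$(k-1)dj+j-b\le\ord_p|J|\le kjr^2$, this proves \eqref{goal}.
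\end{proof}

\begin{thm}\label{main}
Let $X$ be a proper smooth connected curve of genus at least two, with
a tower in which all $X_n$ are connected.
\begin{enumerate}
\item Assume that $\theta$ has no multiple zero and that all critical
points are classical. Let $g_n$ be the genus of $X_n$, and let
$g_n^{\mathrm{ss}}$ be the sum of the genera of the supersingular
normalized components of its stable reduction. Then
\[
 \lim_{n\to\infty}g_n^{\mathrm{ss}}/g_n=1.
\]
\item Assume that the tower is full and that all critical points are
non-degenerate. Then there is $n_0$ such that the quotient of the
Jacobian of $X_n$ by the image of that of $X_{n_0}$ has good
supersingular reduction for all $n\ge n_0$.
\end{enumerate}
\end{thm}
\begin{proof}
The minimal skeleton of $X_2$ is compact and has no classical point, so
it lies over $X\setminus Z$. The group $G_2$ is pro-$p$. By Lemma
\ref{disc}, all loops of $X_n$ lie in the preimage of this skeleton. By
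Proposition \ref{regular}, some $H_N$ fixes this preimage pointwise.
Hence $h^1(X_n)=h^1(X_n/H_N)$.

In case 1, we have $\fh\ne0$, so $H_N$ is infinite. By the
Riemann--Hurwitz formula, $X_n/H_N$ has genus $o(d_n)$, while
$g_n\ge d_n$. Thus $h^1(X_n)=o(d_n)$. For the same reason, each
non-critical point has a neighbourhood $U$ with $g(X_n|U)=o(d_n)$.
Theorem \ref{local} applies at the critical points. By compactness,
$g^{\ns}(X_n|X)=o(d_n)$. This proves 1.

In case 2, $H_N$ is open, so $h^1(X_n)$ is constant for large $n$. By
Theorem \ref{structure}, the non-supersingular components lie over a
compact subset of $X\setminus Z$. For large $n$, the transition maps
are bijective and purely inseparable on them. So the quotient has toric
rank zero, and its reduction is isogenous to a quotient of a product
of supersingular Jacobians.
\end{proof}

\section{Examples}
\begin{cor}\label{abelian}
Let $X$ be any proper smooth connected curve of genus at least two, and
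let $X_n$ be its maximal abelian \'etale covering of exponent $p^n$.
Then $g_n^{\mathrm{ss}}/g_n\to1$.
\end{cor}
\begin{proof}
Realize $H_1(X,\Zp)$ as a group of unipotent block matrices. The
$\omega_\lambda$ are, up to sign, the holomorphic forms $\HT(\lambda)$
for $\lambda\in H^1(X,\Qp)$. So the critical points are classical. By
the Hodge--Tate sequence these forms span $H^0(X,\Omega^1)$, so they
have no common zero.
\end{proof}

\begin{cor}\label{LT}
A tower is full if $V(\tx)$ generates the Lie algebra $\fg$ for all
$\tx$. For every finite extension $K$ of $\Qp$, including $p=2$, the
Lubin--Tate tower and the Drinfeld tower for $GL_2(K)$, with fixed
determinant, are full and have only non-degenerate critical points.
\end{cor}
\begin{proof}
The first claim follows from Proposition \ref{full}. In the two towers,
$\fg$ is a form of $\mathfrak{sl}_2$ over $K$. By \cite{DR},
$\theta(\tx)$ spans the nilpotent line in $\fg\otimes_K\C$ given by the
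Hodge--Tate period. This line is stable under $K$, so $V=V(\tx)$ is a
$K$-subspace. The line lies in no Borel subalgebra defined over $K$.
Indeed, in the first case the period is not in $\mathbb P^1(K)$, and in
the second case $\fg$ is anisotropic. So $V$ is not a proper
subalgebra. As $\dim_K\fg=3$, we get $V+[V,V]=\fg$.
\end{proof}

\begin{prop}\label{open}
Let $X$ be proper and connected of genus $g\ge2$. The representations
$\pi_1(X)\to G$ whose tower is full and whose Sen operator vanishes
nowhere form an open set for uniform convergence. This set is nonempty
if $2\le\dim G\le g$.
\end{prop}
\begin{proof}
Using finitely many charts, choose standard discs around all classical
points. They serve for all representations in a given class modulo
$p^c$. Take a representation in the set. Cover its critical points by
finitely many open discs, each inside the disc $B(x,3)$ of a standard
disc. By Lemma \ref{sen}, there is $a$ such that
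\begin{equation}\label{cond}
 A_1(\tx)\not\subset p^aM\ \text{ everywhere},\qquad
 A_1(\tx)\supset p^a\fg_0\ \text{ outside these discs}.
\end{equation}
Conversely, \eqref{cond} for some $a$ implies membership in the set.
Indeed, by continuity $\theta$ vanishes nowhere, and $V=\fg$ outside
the open discs. The standard discs around them then have $\fm=\fg$, and
Proposition \ref{full} applies inside. If two representations agree
modulo $p^{2j}$, their terms $F_1$ agree modulo $p^j$. So \eqref{cond}
is an open condition.

Regard $\pi_1(X)$ as the completion of a surface group. Rational
Lagrangian subspaces of $H^1$ are Zariski dense, and the kernel
$H^1(X,\mathcal O)$ of $\HT$ over $\C$ is Lagrangian. So there is a
rational Lagrangian $L$ with
$\HT\colon L\otimes\C\cong H^0(X,\Omega^1)$. It comes from a free
quotient of the surface group, with generators
$\gamma_1,\dots,\gamma_g$. A general subspace of $L$ of dimension
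$\dim G$ gives forms without common zero. Dually, we get a homomorphism
$\chi\colon\pi_1(X)\to\fg_0$ through the free quotient, whose abelian
tower satisfies \eqref{cond} for suitable discs.

For large $j$, define $\rho$ on the free quotient by
$\rho(\gamma_i)=\exp(p^{2j}\chi(\gamma_i))$. Then
$\log\rho\equiv p^{2j}\chi$ modulo $p^{4j-1}$. Interpolate the two
expansions at $f=tp^ju$ for $t=1,2,3$. This shows that
$p^{-2j}F_1^\rho-F_1^\chi$ has norm $O(p^{-j})$, uniformly in $\tx$ and
$\delta$. So $\rho$ satisfies \eqref{cond} with $a+2j$ in place of $a$.
\end{proof}

\end{document}
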